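\documentclass[11pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\vph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\artanh}{artanh}

\title{{\bf
{\large A LINEAR RIGIDITY ESTIMATE FOR MAPS FROM $S^2$ TO $S^2$}\\
{\large OF ARBITRARY DEGREE}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

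\begin{document}
\maketitle

\begin{abstract}
We show that a degree $k\geq1$ map from $S^2$ to $S^2$ whose energy exceeds $4\pi k$ by $\de<8\pi$ is a single rational map of degree $k$, moved by a field of M\"obius transformations of the target. For $\de$ bounded away from $8\pi$ the field has energy at most $C\de$, with $C$ independent of $k$; if only rotations are allowed, the bound is $Ck\de$. The factor $k$ and the threshold $8\pi$ are optimal. The rigidity estimates of Bernand-Mantel, Muratov and Simon \cite{BMS} and of Rupflin \cite{Rupflin} both follow.
\end{abstract}

\section{Introduction}

A map $u\in W^{1,2}(S^2,S^2)$ has a harmonic map energy and a degree,
$$E(u)=\frac12\int|Du|^2,\qquad \deg u=\frac1{4\pi}\int u\cdot(\pa_1u\times\pa_2u).$$
The degree is an integer because smooth maps are dense \cite{SU}. The \emph{defect}
$$\de(u):=E(u)-4\pi\deg u$$
is nonnegative, and vanishes exactly when $u$ is a rational (that is, holomorphic) map. We state our results for positive degree; negative degrees follow by reflection.

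Bernand-Mantel, Muratov and Simon \cite{BMS} proved that for each $u$ of degree one there is a M\"obius map $v$ with
\begin{equation}\label{deg1}
\int|D(u-v)|^2\leq C\de(u).
\end{equation}
Shorter proofs were found by Topping \cite{Topping}, using the harmonic map flow, and by Hirsch and Zemas \cite{HZ}. See \cite{GLZ} for higher dimensions and \cite{RW} for domains of positive genus. In higher degree, \eqref{deg1} fails, as Deng, Sun and Wei \cite{DSW} discovered. Rupflin \cite{Rupflin} showed that it fails even qualitatively, and proved the strongest substitute that we know of. She partitions the domain and compares $u$ with a different rational map on each piece, with error $C(k)\,\de(1+|\log\de|)$. In that formulation the logarithm is necessary.

The failure occurs because a concentrated bubble can be rotated relative to the rest of the map at very little cost. We show here that slowly varying motions of the target are the only obstruction. Once they are allowed, one rational map suffices and the estimate is linear in every degree.

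We realise the M\"obius group as the matrix group $G=SO^+(1,3)\supset SO(3)$. The action $y\mapsto g[y]$ of $g\in G$ on $S^2$ is defined by asking that $g(1,y)$ be a multiple of $(1,g[y])$. For $M:S^2\to G$ we write $M[v]$ for the map $x\mapsto M(x)[v(x)]$. The letters $C$ and $c$ denote positive universal constants; in particular they never depend on the degree.

\begin{thm}\label{main}
Suppose that $u\in W^{1,2}(S^2,S^2)$ has degree $k\geq1$ and $\de(u)<8\pi$, and set $\ell=\artanh\sqrt{\de(u)/8\pi}$. Then there exist a rational map $v$ of degree $k$ and fields $M\in (W^{1,2}\cap L^\infty)(S^2,G)$ and $R\in W^{1,2}(S^2,SO(3))$ such that
$$u=M[v]=Rv$$
and
\begin{equation}\label{main_est}
\|M-I\|_{W^{1,2}}+\|\dist(M,SO(3))\|_{L^\infty}\leq e^{C\ell}-1,\qquad \int|DR|^2\leq Ck\ell^2.
\end{equation}
In particular, if $\de(u)\leq4\pi$ then
$$\int|DM|^2\leq C\de(u)\qquad\text{and}\qquad\int|DR|^2\leq Ck\,\de(u).$$
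\end{thm}

Conversely, $\de(Rv)\leq\int|DR|^2$ whenever $v$ is rational, so the linear rate cannot be improved. Theorem \ref{main} leads to a direct extension of \eqref{deg1}, with no restriction on the degree or on the defect.

\begin{thm}\label{weighted}
For each $u\in W^{1,2}(S^2,S^2)$ of degree $k\geq1$ there is a rational map $v$ of degree $k$ such that
\begin{equation}\label{weighted_est}
\int\frac{|D(u-v)|^2}{\log(e+|Dv|)}\leq Ck\,\de(u)\qquad\text{and}\qquad\int|u-v|^2\leq C\de(u).
\end{equation}
Moreover, for every M\"obius map $\vph$ there is $Q\in SO(3)$ such that \eqref{weighted_est} holds with $u\circ\vph$ and $Qv\circ\vph$ in place of $u$ and $v$.
\end{thm}

For $k=1$, the choice $\vph=v^{-1}$ makes the weight constant and gives \eqref{deg1}. For general $k$ we obtain Rupflin's theorem with explicit dependence on the degree: \cite[Theorem 1.1]{Rupflin} follows from the next statement on taking $\ep=\min\{\frac12,\de(u)^\alpha\}$ with $\alpha\geq\frac12$.

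\begin{cor}\label{partition}
Let $u\in W^{1,2}(S^2,S^2)$ have degree $k\geq1$, and let $\ep\in(0,\frac12]$. Then there are nonconstant rational maps $v_i$ of total degree $k$, and a partition of $S^2$ into sets $\Omega_i$, each the complement of finitely many disjoint round discs, such that
$$\int_{\Omega_i}|D(u-v_i)|^2\leq Ck^2\log(k/\ep)\,\de(u)+\ep^2,\qquad\int_{S^2\setminus\Omega_i}|Dv_i|^2\leq\ep^2,$$
and $v_i$ has oscillation at most $\ep$ on each disc of $S^2\setminus\Omega_i$.
\end{cor}

In Section \ref{sharp_sect} we show that the factor $k$ in both theorems, the logarithmic weight in \eqref{weighted_est} and the threshold $8\pi$ are all optimal.

As in \cite{Topping,Rupflin}, we use a \L ojasiewicz inequality to bound the length of a path along which the energy decreases. The difference is that our path lies in the group of M\"obius-valued fields, with length measured in a norm that controls first derivatives. A path of finite length then converges strongly in $W^{1,2}$, so no bubbles can form.

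\section{A \L ojasiewicz inequality for motions of the target}

We identify $S^2$ with $\C\cup\{\infty\}$ by $z\mapsto(2z,1-|z|^2)/(1+|z|^2)$, and compute conformally invariant integrals in the plane. An $\R^3$-valued one-form is then a pair $\sigma=(\sigma_1,\sigma_2)$, and we set $D^\perp f=(\pa_2f,-\pa_1f)$. We write $\|\cdot\|_p$ for the $L^p$ norm and take $\|f\|_{W^{1,2}}=\|f\|_2+\|Df\|_2$ on $S^2$.

For $y\in S^2$, let $\Pi_y$ be the orthogonal projection onto the pairs with $\sigma_1\perp y$ and $\sigma_2=-y\times\sigma_1$. The antiholomorphic part of $Du$ is $\om=\om_u:=\Pi_uDu$. Explicitly $\om_1=\frac12(\pa_1u+u\times\pa_2u)$, so $|\om|^2=\frac12|Du|^2-u\cdot(\pa_1u\times\pa_2u)$, and we have
\begin{equation}\label{omega}
\int|\om|^2=\de(u),\qquad 2\,\om_1\times\om_2=-|\om|^2u.
\end{equation}

We identify $\xi=(a,b)\in\R^3\times\R^3$ with the element $(t,y)\mapsto(b\cdot y,\,tb+a\times y)$ of the Lie algebra of $G$. It generates the vector field $a\times y+b-(b\cdot y)y$ on $S^2$. The differential $g_*$ of a M\"obius map is an orientation preserving similarity of tangent planes, so it commutes with taking antiholomorphic parts. If $u=M[w]$ and $(DM)M^{-1}=(\alpha,\beta)$, the chain rule therefore gives
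\begin{equation}\label{chain}
\om_u=M_*\om_w+\Pi_u(\alpha\times u+\beta).
\end{equation}
This proves the converse estimate stated after Theorem \ref{main}.

Now let $\xi=(a,b)$ be a smooth field on $S^2$. The similarity $(e^{t\xi})_*$ scales lengths at $u$ by $1-t\,b\cdot u+O(t^2)$. Also $\langle\om,Da\times u\rangle=\langle\om,D^\perp a\rangle$, because $u\times\om_1=-\om_2$ and $u\times\om_2=\om_1$. Thus \eqref{omega} and \eqref{chain} give, for every $u\in W^{1,2}(S^2,S^2)$,
\begin{equation}\label{variation}
\frac12\frac{d}{dt}\Big|_{t=0}E(e^{t\xi}[u])=\int\Big(\langle\om,D^\perp a+Db\rangle+2\,b\cdot(\om_1\times\om_2)\Big).
\end{equation}
We measure $\xi$ by
$$\|\xi\|:=\|a\|_{W^{1,2}}+\|Db\|_2+\|b\|_\infty,$$
and define $\eta(u)$ to be the supremum of \eqref{variation} over smooth $\xi$ with $\|\xi\|\leq1$. The term $\|b\|_\infty$ will keep our fields in a compact subset of $G$. The key lemma says that the slope remains large in spite of this constraint.

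\begin{lemma}\label{key}
There is a universal $\kappa\geq1$ such that every $u\in W^{1,2}(S^2,S^2)$ with $\de=\de(u)<8\pi$ satisfies
$$\Big(1-\frac{\de}{8\pi}\Big)\sqrt\de\leq\kappa\,\eta(u).$$
\end{lemma}

For smooth $u$ with tension field $\tau(u)$ we have $\eta(u)\leq C\|\tau(u)\|_2$. Lemma \ref{key} therefore strengthens Topping's inequality $\de\leq C\|\tau(u)\|_2^2$ for small $\de$, \cite[Lemma 1]{rigidity}. For other extensions of that inequality see \cite{Rupflin,Waldron}.

We need two facts about Poisson's equation. The first is classical.

\begin{lemma}\label{wente}
For $X\in W^{1,2}(S^2,\R^3)$, the equation $\Delta W=2\,\pa_1X\times\pa_2X$ has a solution $W\in W^{1,2}(S^2,\R^3)$. In any stereographic chart it satisfies
$$\|DW\|_2^2\leq\frac1{8\pi}\|DX\|_2^4,\qquad\sup_{p\in\R^2}\int_{\R^2}\frac{|DW|}{|x-p|}\,dx\leq C\|DX\|_2^2.$$
\end{lemma}

\begin{proof}
On smooth maps $S^2\to\R^3$ modulo constants, the trilinear form
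$$T(f,g,h)=\frac12\int f\cdot(\pa_1g\times\pa_2h+\pa_1h\times\pa_2g)$$
is symmetric. The isoperimetric inequality \cite{Wente} states that $|T(f,f,f)|\leq(32\pi)^{-1/2}\|Df\|_2^3$. By a theorem of Banach \cite{Banach}, a symmetric multilinear form on an inner product space has the same norm as its restriction to the diagonal. Hence $|2T(f,X,X)|\leq(8\pi)^{-1/2}\|Df\|_2\|DX\|_2^2$, and this extends to $X\in W^{1,2}$ by density. The Riesz representation theorem gives $W$ and the first estimate.

By \cite{CLMS}, $\pa_1X\times\pa_2X$ has norm at most $C\|DX\|_2^2$ in the Hardy space $\mathcal H^1(\R^2)$, and consequently $\|D^2W\|_{L^1(\R^2)}\leq C\|DX\|_2^2$; see also \cite[Chapter 3]{Helein}. Integration along rays from $p$ shows that $\int|f|/|x-p|\leq\int|Df|$ for $f\in L^2(\R^2)$ with $Df\in L^1$. We apply this to $f=DW$.
\end{proof}

The second fact plays the role of the Michael--Simon inequality, but does not ask for a conformal parametrisation.

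\begin{lemma}\label{area}
Suppose that $V\in W^{1,2}(S^2,\R^3)$ and that $-\Delta V=\mu$ is a measure of total variation $\|\mu\|$. Then, with $X$ and $W$ as in Lemma \ref{wente},
$$\int|\pa_1V\times\pa_2V|\leq C\|\mu\|^2,\qquad\int|DV||DW|\leq C\|\mu\|\,\|DX\|_2^2.$$
\end{lemma}

\begin{proof}
Project from a point that is not an atom of $\mu$. Since $\mu(S^2)=0$, Green's representation formula gives
$$DV(x)=-\frac1{2\pi}\int K_p(x)\,d\mu(p),\qquad K_p(x)=\frac{x-p}{|x-p|^2},$$
for almost every $x$. The second estimate now follows from Lemma \ref{wente}. For the first, antisymmetry of the cross product gives
$$\pa_1V\times\pa_2V=\frac1{8\pi^2}\iint\det(K_p,K_q)\,d\mu(p)\times d\mu(q).$$
The determinant vanishes if $p=q$. Otherwise a similarity of the plane reduces to the case $p=0$, $q=e_1$, and so
$$\int_{\R^2}|\det(K_p,K_q)|\,dx=\int_{\R^2}\frac{|x_2|}{|x|^2|x-e_1|^2}\,dx<\infty.\eqno\qedhere$$
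\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Write $\eta=\eta(u)$. We may assume that $\eta\leq\sqrt\de$. There are no harmonic one-forms on $S^2$, so we have an orthogonal decomposition
$$\om=DX+D^\perp Y$$
with $X,Y\in W^{1,2}(S^2,\R^3)$ of mean zero. In particular $\|DX\|_2^2\leq\de$. Taking $b=0$ and letting $a\to Y$ in \eqref{variation}, we find that $\|DY\|_2\leq C\eta$. It follows that
$$\|\om_1\times\om_2-\pa_1X\times\pa_2X\|_1\leq C\eta\sqrt\de\leq C\eta.$$
Let $W$ be given by Lemma \ref{wente}. Taking $a=0$ in \eqref{variation}, we obtain for all smooth $b$ that
\begin{align*}
\Big|\int\langle D(X-W),Db\rangle\Big|&=\Big|\int\langle\om,Db\rangle+2\,b\cdot(\pa_1X\times\pa_2X)\Big|\\
&\leq C\eta\,(\|Db\|_2+\|b\|_\infty).
\end{align*}
We now use the duality between $W^{1,2}\cap L^\infty$ and $W^{-1,2}+L^1$, in the spirit of Bourgain and Brezis \cite{BB}. Apply the Hahn--Banach theorem to the subspace of pairs $(Db,b)$ in $L^2\oplus C^0$, and project the resulting $L^2$ form onto gradients. This gives $Z\in W^{1,2}$ and a measure $\mu$ with $\|DZ\|_2+\|\mu\|\leq C\eta$, such that $V:=X-W-Z$ solves $-\Delta V=\mu$. Thus
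$$\|\om-D(W+V)\|_2\leq C\eta.$$
Using \eqref{omega}, and then Lemmas \ref{wente} and \ref{area}, we conclude that
\begin{align*}
\de=2\int|\om_1\times\om_2|
&\leq2\int|\pa_1(W+V)\times\pa_2(W+V)|+C\eta\sqrt\de\\
&\leq\int\Big(|DW|^2+2|DW||DV|+2|\pa_1V\times\pa_2V|\Big)+C\eta\sqrt\de\\
&\leq\frac{\de^2}{8\pi}+C\big(\eta\de+\eta^2+\eta\sqrt\de\big).
\end{align*}
The last bracket is at most $C\eta\sqrt\de$, and the lemma follows.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{weighted}}

We will build $M$ and $R$ as infinite products. Write $|g|_\op$ for the operator norm of $g\in G$. By the polar decomposition, $|g^{-1}|_\op=|g|_\op\geq1$ and $\dist(g,SO(3))\leq C(|g|_\op-1)$.

\begin{lemma}\label{product}
Suppose that $h_0,h_1,\ldots:S^2\to G$ satisfy
$$\Lambda:=\prod_j\big\||h_j|_\op\big\|_\infty<\infty,\qquad\Sigma:=\sum_j\|h_j-I\|_{W^{1,2}}<\infty.$$
Then $h_0\cdots h_{n-1}$ converges in $W^{1,2}$ to a map $H:S^2\to G$ with $|H|_\op\leq\Lambda$ and $\|H-I\|_{W^{1,2}}\leq\Lambda\Sigma$.
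\end{lemma}

\begin{proof}
Set $H_{m,n}=h_m\cdots h_{n-1}$. Then $|H_{m,n}|_\op\leq\Lambda$. Telescoping and the product rule show that $H_{m,n}$ converges in $L^2$ as $n\to\infty$, and that $\|H_{m,n}-I\|_{W^{1,2}}\leq\Lambda\sum_{j\geq m}\|h_j-I\|_{W^{1,2}}$. For $n,n'>m$ we have
$$D(H_{0,n}-H_{0,n'})=(DH_{0,m})(H_{m,n}-H_{m,n'})+H_{0,m}D(H_{m,n}-H_{m,n'}).$$
The second term is uniformly small in $L^2$ if $m$ is large. For fixed $m$, the first tends to zero in $L^2$ as $n,n'\to\infty$, by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In place of a flow we use the discrete descent familiar from Ekeland's variational principle \cite{Ekeland}. Set $F(w)=\artanh\sqrt{\de(w)/8\pi}$ if $\de(w)<8\pi$, and $F(w)=\infty$ otherwise. When $F(w)<\infty$, call a smooth field $\xi$ \emph{admissible for} $w$ if $\|\xi\|\leq1$ and
\begin{equation}\label{admissible}
\|\xi\|\leq6\kappa\big(F(w)-F(e^\xi[w])\big).
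\end{equation}
The zero field is always admissible. If $\de=\de(w)\in(0,8\pi)$, then Lemma \ref{key} gives
$$\sup_{\|\xi\|\leq1}\Big|\frac d{dt}\Big|_{t=0}F(e^{t\xi}[w])\Big|=\frac{\eta(w)}{\sqrt{8\pi\de}\,(1-\de/8\pi)}\geq\frac1{\kappa\sqrt{8\pi}}>\frac1{6\kappa},$$
so there is a nonzero admissible field for which \eqref{admissible} is strict.

Let $u_0=u$. Given $u_j$, choose an admissible field $\xi_j=(a_j,b_j)$ whose norm is at least half the supremum of the norms of all fields admissible for $u_j$, and set $u_{j+1}=e^{\xi_j}[u_j]$. Each $u_j$ has degree $k$ and defect at most $\de(u)$. Summing \eqref{admissible}, we have
$$L:=\sum_j\|\xi_j\|\leq6\kappa\ell.$$

The symmetric part of the matrix $\xi=(a,b)$ has operator norm $|b|$, so $|e^{s\xi}|_\op\leq e^{|s||b|}$, however large $a$ may be. From $e^\xi-I=\int_0^1\xi e^{s\xi}ds$ and $De^\xi=\int_0^1e^{s\xi}(D\xi)e^{(1-s)\xi}ds$ we deduce that
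\begin{equation}\label{exp}
\|e^{s\xi_j}-I\|_{W^{1,2}}\leq C\|\xi_j\|\qquad\text{for }|s|\leq1.
\end{equation}
By Lemma \ref{product}, the fields $M_n=e^{-\xi_0}\cdots e^{-\xi_{n-1}}$ converge in $W^{1,2}$ to some $M$ with $|M|_\op\leq e^L$ and $\|M-I\|_{W^{1,2}}\leq CLe^L$. This gives the first estimate of \eqref{main_est}.

The $M_n$ take values in a fixed compact subset of $G$. Hence $u_n=M_n^{-1}[u]$ converges strongly in $W^{1,2}$ to $v:=M^{-1}[u]$, which therefore has degree $k$ and defect at most $\de(u)$. If $\de(v)$ were positive, some $\xi\neq0$ would be admissible for $v$ with strict inequality in \eqref{admissible}. By continuity it would be admissible for $u_j$ for all large $j$, which is incompatible with $\|\xi_j\|\to0$. So $v$ is rational.

It remains to realise each step by rotations. Fix $j$ and set $w_s=e^{s\xi_j}[u_j]$ for $s\in[0,1]$. Then
$$\pa_sw_s=\gamma_s\times w_s,\qquad\text{where }\gamma_s:=a_j+w_s\times b_j.$$
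By \eqref{exp} we have $\|Dw_s\|_2\leq C(1+\|Du_j\|_2)\leq C\sqrt k$. Using the bound on $\|b_j\|_\infty$ once more, we find that $\|\gamma_s\|_{W^{1,2}}\leq C\sqrt k\,\|\xi_j\|$. Let $\hat\gamma_s$ be the matrix of $y\mapsto\gamma_s\times y$, and define $\rho_s:S^2\to SO(3)$ by $\pa_s\rho_s=\hat\gamma_s\rho_s$ and $\rho_0=I$. This field is a smooth function of $(\xi_j,u_j)$, so it lies in $W^{1,2}$, and $u_{j+1}=\rho_1u_j$. Since $\pa_s(\rho_s^{-1}D\rho_s)=\rho_s^{-1}(D\hat\gamma_s)\rho_s$, the field $h_j:=\rho_1^{-1}$ satisfies
$$\|h_j-I\|_{W^{1,2}}\leq C\int_0^1\|\gamma_s\|_{W^{1,2}}\,ds\leq C\sqrt k\,\|\xi_j\|.$$
Lemma \ref{product}, now with $\Lambda=1$, lets us pass to the limit in $u=h_0\cdots h_{n-1}u_n$. We obtain $u=Rv$ with $\|DR\|_2\leq C\sqrt k\,L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
Write $\de=\de(u)$. If $\de>4\pi$ then any rational $v$ of degree $k$ will do, in every gauge, because $\int|u-v|^2\leq16\pi$ and
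\begin{equation}\label{trivial}
\int|D(u-v)|^2\leq4E(u)+4E(v)=32\pi k+4\de\leq12k\de.
\end{equation}
The case $\de=0$ is also clear. Otherwise take $v$ and $M$ from Theorem \ref{main}. Then $M$ takes values in a universal compact set, and $f:=|M-I|$ satisfies $\|f\|_{W^{1,2}}^2\leq C\de$. The action of $G$ is smooth, so
\begin{equation}\label{pointwise}
|u-v|\leq Cf,\qquad|D(u-v)|\leq C|DM|+Cf|Dv|.
\end{equation}
The second estimate of \eqref{weighted_est} is immediate. Trudinger's inequality \cite{Trudinger} gives a universal $C_0$ with $\int\exp(f^2/C_0\de)\leq C$. We apply Young's inequality $st\leq e^s+t\log(1+t)$ with $s=f^2/C_0\de$ and $t=|Dv|^2/\log(e+|Dv|)$. As $t\log(1+t)\leq2|Dv|^2$, this yields
$$\int\frac{f^2|Dv|^2}{\log(e+|Dv|)}\leq C_0\de\,(C+16\pi k),$$
and the first estimate follows from \eqref{pointwise}.

Finally, let $\vph$ be a M\"obius map. The quantities $\|DM\|_2$ and $\|\dist(M,SO(3))\|_\infty$ are at most $C\sqrt\de$, and do not change if $M$ is replaced by $M\circ\vph$. By the Poincar\'e inequality, the mean of $M\circ\vph$ is within $C\sqrt\de$ of some $Q\in SO(3)$, and $\tilde M:=(M\circ\vph)Q^{-1}$ satisfies $\|\tilde M-I\|_{W^{1,2}}\leq C\sqrt\de$. Since $u\circ\vph=\tilde M[Qv\circ\vph]$, the argument above applies again.
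\end{proof}

\section{Proof of Corollary \ref{partition}}

What is left is to separate the scales of one rational map.

\begin{proof}
By \eqref{trivial} we may assume that $\de=\de(u)\leq4\pi$. Let $v$ and $M$ be as above. Set $\la=(\ep/k)^N$ for a large universal $N$. We call a quantity \emph{negligible} if it is bounded by $Ck^C\la$, with $C$ independent of $N$. Taking $N$ large makes each such quantity smaller than any prescribed power of $\ep/k$.

\emph{Step 1: Decay on annuli.} Let $P=\{z\in\C:v(z)\in\{0,1,\infty\}\}$, so that $2\leq|P|\leq3k$. Suppose that $P$ misses the annulus $r_1<|z-p|<r_2$, where $0\leq r_1<r_2\leq\infty$. We claim that, with the flat metric on the domain,
\begin{equation}\label{annulus}
|z-p||Dv|\leq Ck^2\theta,\qquad\theta:=\frac{r_1}{|z-p|}+\frac{|z-p|}{r_2},
\end{equation}
for $2r_1<|z-p|<r_2/2$. Indeed, each of the functions $f_1=v$, $f_2=v-1$, $f_3=(v-1)/v$ has its finite zeros and poles in $P$, and satisfies
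$$|Dv|\leq C|f_i'/f_i|,\qquad(z-p)f_i'/f_i=m_i+O(k\theta),$$
where $m_i\in[-k,k]$ is its winding number around the annulus. This gives \eqref{annulus} if $k\theta\geq c$, or if some $m_i$ vanishes. But if $k\theta<c$ and $m_1,m_3\neq0$, then $f_2=(f_1'/f_1)/(f_3'/f_3)$ has winding number $m_2=0$.

\emph{Step 2: The pieces.} A \emph{cluster} is a set $\Ga\subset P$ of diameter $d_\Ga>0$ with $\dist(\Ga,P\setminus\Ga)\geq\la^{-2}d_\Ga$; this includes $P$ itself. Any two clusters are nested or disjoint, so there are fewer than $3k$ of them. The maximal proper subclusters $\Ga'$ of $\Ga$ are its \emph{children}. Pick $p_\Ga\in\Ga$ and let $B_\Ga$ be the disc of radius $d_\Ga/\la$ about $p_\Ga$. The concentric discs $4B_{\Ga'}$ of the children are disjoint and lie in $\frac14B_\Ga$. Thus the sets
$$\Omega_\Ga=B_\Ga\setminus\bigcup_{\Ga'}B_{\Ga'}\qquad\text{and}\qquad\Omega_\infty=S^2\setminus B_P$$
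partition $S^2$, and their adjacency graph is a tree.

By \eqref{annulus}, $v$ has negligible oscillation on each annulus $4B_\Ga\setminus\frac14B_\Ga$, and negligible oscillation and Dirichlet norm on $\Omega_\infty$. For the rest of this step, rotate the coordinate on the target so that $|v|\leq Ck$ on all these sets. Let $c_\Ga$ be a value of $v$ on $\pa B_\Ga$, let $f_\Ga$ be the sum of the principal parts of $v$ at its poles in $B_\Ga$, and put $g_\Ga=v-f_\Ga-c_\Ga$. Cauchy's formula on the circles $\pa(\frac13B_\Ga)$ and $\pa(3B_\Ga)$ shows that $f_\Ga$ is negligible outside $B_\Ga$ and that $g_\Ga$ is negligible on $B_\Ga$, in both the supremum and the Dirichlet norm. Define
$$v_\Ga=c_\Ga+f_\Ga-\sum_{\Ga'}f_{\Ga'}.$$
Its poles are those of $v$ in $\Omega_\Ga$, so the degrees of the $v_\Ga$ add up to $k$. Moreover
$$v-v_\Ga=g_\Ga+\sum_{\Ga'}f_{\Ga'},\qquad v_\Ga-c_{\Ga'}=g_{\Ga'}-g_\Ga-\sum_{\Ga''\neq\Ga'}f_{\Ga''},$$
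where the sums run over children of $\Ga$. Hence, in both norms, $v_\Ga$ differs negligibly from $v$ on $\Omega_\Ga$, and from a constant on each disc of $S^2\setminus\Omega_\Ga$. The same is true of the corresponding maps into $S^2\subset\R^3$: adding a function $h$ with $|h|\leq1$ in the coordinate changes a map $w$ by at most $C|h|$, and its derivative by at most $C|Dh|+C|h||Dw|$.

\emph{Step 3: Comparison with $u$.} Fix $\Ga$. Partition it into its children and the remaining singletons. Denote these parts by $P_q$, where $q$ is the point $p_{\Ga'}$ or the single point, respectively. For each $q$, one of the annuli
$$\la^{3j+3}d_\Ga\leq|z-q|<\la^{3j}d_\Ga,\qquad j=1,\ldots,3k,$$
misses $P$. The points of $P$ that it surrounds form either $\{q\}$ or a proper subcluster of $\Ga$, and so lie in $P_q$. Thus $P\cap B(q,r)\subset P_q$ for $r:=\la^{9k+3}d_\Ga$. By \eqref{annulus}, with $r_1=\diam P_q$ and $r_2=r$, the map $v$ has negligible Dirichlet norm on $\Omega_\Ga\cap B(q,\la r)$.

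The remaining set $\Omega_\Ga^*=\Omega_\Ga\setminus\bigcup_qB(q,\la r)$ has distance at least $\la r/2$ from $P$, so $|Dv|\leq Ck/(\la r)$ there. If $\vph(z)=p_\Ga+d_\Ga z/\la$, then $\vph^{-1}(\Omega_\Ga^*)$ lies in the unit disc, and on it $|D(v\circ\vph)|\leq Ck\la^{-9k-5}$. Theorem \ref{weighted} now provides a rotation $Q_\Ga$ with
$$\int_{\Omega_\Ga^*}|D(u-Q_\Ga v)|^2\leq CNk^2\log(k/\ep)\,\de.$$

Finally, split the tree of pieces into connected subtrees, each containing exactly one $\Omega_\Ga$ for which $v_\Ga$ is nonconstant. Let $\Omega_i$ be the union of the pieces in such a subtree, and let $v_i=Q_\Ga v_\Ga$. The complement of $\Omega_i$ consists of disjoint discs, each inside a disc of $S^2\setminus\Omega_\Ga$. On $\Omega_i\setminus\Omega_\Ga^*$, both $v$ and $v_i$ have negligible Dirichlet norm, while $|Du|\leq C|DM|+C|Dv|$ and $\int|DM|^2\leq C\de$. All the claims follow once $N$ is fixed large enough.
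\end{proof}

\section{Sharpness}\label{sharp_sect}

\begin{prop}\label{sharp}
\begin{enumerate}
\item[(a)] For each $k\geq1$ there are degree $k$ maps $u$, with arbitrarily small positive defect, such that $\int|DR|^2\geq ck\,\de(u)$ whenever $u=Rv$ with $v$ rational and $R\in W^{1,2}(S^2,SO(3))$.
\item[(b)] Let $k\geq2$, and let $\psi:[0,\infty)\to(0,\infty)$ be nondecreasing with $\limsup_{t\to\infty}\psi(t)/\log t\leq1$. Suppose that for each $u$ of degree $k$ there is a rational $v$ of degree $k$ with $\int|D(u-v)|^2/\psi(|Dv|)\leq K\de(u)$. Then $K\geq ck$.
\item[(c)] For each $k\geq1$ there is a sequence of degree $k$ maps $u_n$ with $\de(u_n)\to8\pi$ that cannot be written as $M_n[v_n]$ with $v_n$ rational and $M_n$ bounded in $(W^{1,2}\cap L^\infty)(S^2,G)$.
\item[(d)] If the degree of $u_n$ is allowed to grow, one can arrange in (c) that $\int|D(u_n-M_n[v_n])|^2\to\infty$ for all such $v_n$ and $M_n$.
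\end{enumerate}
\end{prop}

Applying (b) to large multiples of a weight shows that no weight of size $o(\log t)$ can replace the logarithm in \eqref{weighted_est}. Part (d) shows that the degree-independent estimate does not extend beyond $8\pi$ even if an additive error is permitted.

\begin{proof}
(a) Since $\de(u)\leq\int|DR|^2$, we may assume that $k$ is large. Let $w(z)=z^k$, and define a Lipschitz map $X:S^2\to\C\times\R=\R^3$ by $X=(\bar z,0)$ for $|z|\leq1$ and $X=(1/z,0)$ for $|z|\geq1$. Then $\int|DX|^2=4\pi$. The form $DX$ is fixed by $\Pi_{e_3}$ inside the unit circle and by $\Pi_{-e_3}$ outside it, while $|w\mp e_3|\leq2|z|^{\pm k}$ in these two regions. Hence $\|DX-\Pi_wDX\|_2^2\leq C/k$.

Let $u=e^{t(0,X)}[w]$ and $\sigma=\Pi_uDX$. By \eqref{chain}, $\om_u=t\,\Pi_wDX+O(t^2)$. For all small $t\in(0,1/k)$ we therefore have
$$0<\de(u)\leq Ct^2,\qquad\int\langle\om_u,DX\rangle\geq t,\qquad\|\sigma-DX\|_2^2\leq C/k.$$
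Suppose that $u=Rv$ with $v$ rational, and write $(DR)R^{-1}=(\alpha,0)$. Then $\om_u=\Pi_u(\alpha\times u)$ by \eqref{chain}, so $\langle\om_u,DX\rangle=\alpha_2\cdot\sigma_1-\alpha_1\cdot\sigma_2$. We replace $\sigma$ by $DX$ and integrate by parts, using $\pa_1\alpha_2-\pa_2\alpha_1=\alpha_1\times\alpha_2$ and $|X|\leq1$. This gives
$$t\leq Ck^{-1/2}\|DR\|_2+C\|DR\|_2^2.$$
Thus $\|DR\|_2^2\geq c\min\{kt^2,t\}=ckt^2$.

(b) We rotate a bubble across a long neck, following the idea of \cite{Rupflin}. Put $m=k-1$, let $Q_s$ be the rotation through a small angle $s>0$ about $e_1$, and for $r\in(0,1)$ let $\chi_r$ be the function $\log|z|/\log r$, truncated to lie in $[0,1]$. Let $u_r$ be the result of applying the field $Q_{s\chi_r}$ to the rational map $z+(r/z)^m$. It has degree $k$, and $\de(u_r)\leq Cs^2/|\log r|$. As $r\to0$, we have $u_r\to\mathrm{id}$ and $u_r(r\,\cdot)\to Q_sw$ in $W^{1,2}_{loc}(\C\setminus\{0\})$, where $w(z)=z^{-m}$.

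Let $v_r$ be the rational maps given by the hypothesis. Along a subsequence, $v_r$ and $v_r(r\,\cdot)$ converge smoothly, away from finitely many points, to rational maps $v_0$ and $w_s$. On compact sets avoiding these points, $\psi(|Dv_r|)$ is bounded at the first scale and is at most $(1+o(1))|\log r|$ at the second. Hence $v_0=\mathrm{id}$ and
$$\int|D(w_s-Q_sw)|^2\leq CKs^2.$$
For small $s$ this forces $\deg w_s=m$. By Hurwitz's theorem, all $k$ preimages under $v_r$ of a generic point $y$ then occur at these two scales. In a target coordinate with $y=\infty$, the function $v_r$ is thus holomorphic on $r/\rho\leq|z|\leq\rho$ for a small fixed $\rho$, and has equal means over the two boundary circles. In the limit we find that $w_s(\infty)=v_0(0)=e_3$.

Now let $s\to0$. Then $Q_s^{-1}w_s\to w$ in the manifold of rational maps of degree $m$, which is immersed in $L^2$ by $v\mapsto Dv$. A subsequence of $(Q_s^{-1}w_s-w)/s$ therefore converges to a holomorphic vector field $h$ along $w$, with $|h(\infty)|=1$ and $\int|Dh|^2\leq CK$. Averaging $h$ over the rotations $z\mapsto e^{2\pi ij/m}z$ preserves these properties. The average has the form $\zeta\circ w$, for a holomorphic vector field $\zeta$ on $S^2$ with $|\zeta(e_3)|=1$. Since $\|D\zeta\|_2$ is a norm on the finite-dimensional space of holomorphic vector fields, we obtain $CK\geq m\int|D\zeta|^2\geq cm$.

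(c) The antipodal map $A$ has degree $-1$ and $\de(A)=8\pi$. In suitable oriented stereographic coordinates centred at a point $p$ and at $-p$, it is $z\mapsto\bar z$. Fix a smooth cut-off $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and modify $A$ to
\begin{equation}\label{glue}
z\mapsto\bar z+\chi(|z|/r)\,(r^2/z)^m.
\end{equation}
This raises the degree by $m$. The $\bar z$-derivative stays bounded as $r\to0$, so the defect changes by $O(r^2)$. Taking $m=k+1$ and $r=1/n$ gives maps $u_n$ that converge to $A$ almost everywhere.

Suppose that $u_n=M_n[v_n]$ as in the statement. Along a subsequence, $M_n\to M$ weakly in $W^{1,2}$ and almost everywhere. The maps $v_n=M_n^{-1}[u_n]$ are bounded in $W^{1,3/2}$ and converge almost everywhere to $v=M^{-1}[A]\in W^{1,2}$. The equation $\pa_1v_n+v_n\times\pa_2v_n=0$ passes to the limit, so $\de(v)=0$ and $\deg v\geq0$. On the other hand, $M$ is a $W^{1,2}$ limit of uniformly bounded smooth maps into $G$, by the mollification argument of \cite{SU}, and these are null-homotopic because $\pi_2(G)=0$. Hence $\deg v=\deg A=-1$, a contradiction.

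(d) Define $u_n$ by making the modification \eqref{glue}, with $m=1$ and $r=n^{-4}$, at every point $p_j$ of a maximal $\frac1n$-separated subset of $S^2$. There are $O(n^2)$ such points, so $\de(u_n)\to8\pi$ and $u_n\to A$ in $L^2$. Each modified disc carries bounded energy, so $\int|Du_n|^{3/2}\leq C(1+n^2r^{1/2})\leq C$ by H\"older's inequality.

Suppose that $h_n=M_n[v_n]-u_n$ has bounded energy along a subsequence. Let $c_j$ be the mean of $h_n$ over the disc $U_j=\{|z|<r^2\}$ about $p_j$. From $2h_n\cdot u_n+|h_n|^2=0$ we get
$$\big|2c_j\cdot u_n+|c_j|^2\big|\leq C|h_n-c_j|.$$
On $U_j$, the rescaled map $u_n(r^2z)$ is uniformly close to $1/z$, which covers a hemisphere. The mean square of the left-hand side over $U_j$ is therefore at least $c|c_j|^2$, and the Poincar\'e inequality gives $|c_j|^2\leq C\int_{U_j}|Dh_n|^2$. Comparing means over the $O(\log n)$ dyadic discs between $U_j$ and $B_j:=B(p_j,1/n)$, we obtain
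$$\int_{B_j}|h_n|^2\leq\frac{C\log n}{n^2}\int_{B_j}|Dh_n|^2.$$
The $B_j$ cover $S^2$ with bounded overlap, so $h_n\to0$ in $L^2$. Thus $M_n[v_n]$ is bounded in $W^{1,3/2}$ and converges to $A$, and we reach the same contradiction as in (c).
\end{proof}

\begin{rmk}
We have not determined the best numerical constants, even in \eqref{deg1}. Nor do we claim that the growth of the bounds \eqref{main_est} as $\de\uparrow8\pi$, or the factor $k^2$ in Corollary \ref{partition}, is optimal.
\end{rmk}

\end{document}
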